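# Subquadratic gossip in dynamic networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** In $k$-gossip, $k\le n$ tokens must reach all $n$ nodes of a network that may change arbitrarily in every round, provided it stays connected. Flooding takes $O(nk)$ rounds. Augustine, Avin, Liaee, Pandurangan and Rajaraman asked whether a distributed token-forwarding algorithm can beat $n^2$ significantly when $k=n$. We show that one can. We give distributed algorithms that take $\tilde O(n\sqrt k)$ rounds against an oblivious adversary and $\tilde O(n^{25/13})$ rounds against a weakly adaptive one. We also give an online broadcast schedule of length $\tilde O(n)$. The best previous broadcast schedule had length $\tilde O(n\sqrt k)$ and was computed offline.

## 1. Introduction

### The problem

There are $n$ nodes with distinct $O(\log n)$-bit identifiers. Tokens named $1,\dots,k$, where $k\le n$, start at arbitrary nodes. The nodes know $n$ and $k$. In round $t$ an adversary supplies a connected graph $G_t$ on the nodes. The goal is to deliver every token to every node. A *token-forwarding* algorithm may only store, copy and send tokens.

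An *oblivious* adversary fixes all the graphs in advance. A *weakly adaptive* adversary chooses $G_t$ knowing the whole past, but not the random choices of round $t$.

We use three communication models.

- **Hello model.** In each round, every node first broadcasts $O(\log n)$ control bits to its neighbours. It then broadcasts at most one token and $O(\log n)$ control bits.
- **Sym-Diff model** (following [6]). The ends of each edge first exchange $O(\log^{3/2}n)$ control bits, based on their states at the start of the round. Each node then sends each neighbour at most one token and $O(\log n)$ control bits.
- **Scheduled broadcast.** A central scheduler sees $G_t$ and tells each node which single token to broadcast. An *offline* scheduler also sees the future graphs. An *online* scheduler does not.

The first two models are distributed.

### Previous results

Kuhn, Lynch and Oshman [9] gave an $O(nk)$-round algorithm. Network coding improves this to $O(n+nk/\log n)$ for messages of logarithmic size, and to $O(n+k)$ for very large messages [7].

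Dutta, Pandurangan, Rajaraman, Sun and Viola [6] proved that token forwarding needs $\Omega(nk/\log n)$ rounds if the adversary sees the current broadcasts before choosing the graph. This led them to the weakly adaptive adversary. Against it, their Sym-Diff protocol takes $\tilde O(n)$ rounds, provided that each node starts with each token independently with constant probability. They also gave offline schedules. These have length $O((n+k)\log^2n)$ if a node may send different tokens to different neighbours, and $O(n\min\{k,\sqrt{k\log n}\})$ for broadcasts.

Augustine et al. [2] studied oblivious adversaries. They gave a *centralized* online algorithm with $\min\{nk,\tilde O(n^{3/2})\}$ rounds, and a distributed bound of $\tilde O(n^{5/3})$ for a restricted class of adversaries. They called the existence of a distributed protocol that significantly beats $O(n^2)$ "an important and basic open question". Their distributed protocol lets a node see the whole token sets of its neighbours, so it uses far more control information than either model above.

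Dinitz, Fineman, Gilbert and Newport [5] later improved on $O(nk)$ for randomly perturbed networks and for random initial placements. For arbitrary networks and placements, I know of no earlier distributed token-forwarding bound below $O(nk)$.

### New results

All bounds hold with high probability (w.h.p.), for every initial placement and with no restriction on degrees. The notation $\tilde O$ hides powers of $\log n$.

**Theorem 1.** In the hello model, $k$-gossip can be solved by token forwarding in $\tilde O(n\sqrt k)$ rounds against an oblivious adversary.

This answers the question of [2]. The same bound follows in the original broadcast model of [9], where nodes do not know their neighbours, if $G_{2t-1}=G_{2t}$ for all $t$.

**Theorem 2.** In the Sym-Diff model, $k$-gossip can be solved by token forwarding in $\tilde O(n^{25/13})$ rounds against a weakly adaptive adversary.

**Theorem 3.** Against an oblivious adversary, an online scheduler can solve $k$-gossip with $O(n\log^2n+k\log^3n)$ rounds of broadcasts.

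A static path needs $\Omega(n)$ rounds. So Theorem 3 determines the worst-case length of broadcast schedules, both online and offline, up to logarithmic factors.

### The idea

The reuse of a node at two different times in Section 5 draws on the key lemma of Bastide, Groenland, Michel, Rambaud and Smolarova [4] on temporal exploration. In their proof, connectivity lets each of many terminals *record* a boundary vertex in every step. A vertex can be recorded only a bounded number of times before it links a walk arriving at one time to a walk leaving later. So the adversary's delays can be charged to vertices. They then pass to a small set of terminals that reaches all the others.

Our accounting for streams of tokens is similar, with buffers in place of a degree bound: a delay fills buffer space, and the buffered token leaves at a later visit (Lemma 4 and Section 5). In Lemma 7, every token copy records a boundary edge, so many copies advance in parallel. Shrinking sets of terminals also appear in Sections 3 and 5.

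Other ingredients have precedents. Routing by buffer heights goes back to [1, 3]. Random hitting sets were used for gossip in [2, 6], random broadcast was analysed in [5], and the decomposition in Section 5 resembles the spiders of [8].

## 2. Tools

Assume $n$ is large, and put $\lambda=\lceil C\log n\rceil$ for a large constant $C$. We use Chernoff bounds also in their standard conditional form. If variables in $[0,1]$ have conditional means at least $p$ given the past, their sum obeys the usual lower tail bound, and likewise for upper tails.

Flooding a message for $r$ rounds informs at least $\min(n,r+1)$ nodes. By time reversal, at least $\min(n,r+1)$ nodes can reach a given node during $r$ given consecutive rounds. This set is its *backward ball*. By flooding minima, the nodes can list the $r$ smallest of their $O(\log n)$-bit values in $rn$ rounds.

A *pebble* is a copy of a token with an $O(\log n)$-bit serial number. A *fresh pebble from $B$* has a new serial number and carries an independent uniformly random token of $B$.

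### The relay rule

Fix an even integer $H$. Each participating node has one of three roles and a level $\ell$.

- A *source* has level $H$ and supplies fresh pebbles.
- A *sink* has level $0$ and absorbs pebbles.
- A *relay* has a stack, initially empty. Its level is the size of the stack.

Roles may change between rounds, except that a relay stays a relay.

Order the nodes by level, breaking ties by identifier. In each round, one pebble moves from $u$ to $v$ exactly when

> $v$ is the lowest neighbour of $u$, $u$ is the highest neighbour of $v$, and $\ell(u)>\ell(v)$.

A pebble is *created* when it moves out of a source. In each round a node sends at most one pebble and receives at most one. Stacks never exceed $H$.

The rule runs in the hello model. Each node first announces its identifier and level. It then announces its highest and lowest neighbours, together with the pebble it offers. Both ends of each edge now know whether a move takes place. All other offers are ignored.

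An edge *skips* an integer if that integer lies strictly between the levels of its ends.

**Lemma 4.** Let $\gamma_t$ be the number of integers skipped by at least one edge in round $t$.

(a) At least $\frac1H\sum_{t\le T}\gamma_t$ pebbles are created in the first $T$ rounds.

(b) A source-to-sink path with at most $H/2$ edges skips at least $H/2$ integers.

*Proof.* (a) Let $xy$ be an edge with $\ell(x)>\ell(y)$. Among adjacent pairs $(u,v)$ with $u\ge x$ and $v\le y$ in the order, choose $u$ highest and then $v$ lowest. Then $v$ is the lowest neighbour of $u$, and $u$ is the highest neighbour of $v$. So a pebble moves from $u$ to $v$, and $uv$ skips everything that $xy$ skips. Hence
$$\sum_{\text{moves }u\to v}(\ell(u)-\ell(v)-1)\ge\gamma_t .$$

Let $\Psi=\frac12\sum_{\text{relays }v}\ell(v)^2$. Charge $-\ell(u)+\frac12$ to each sender $u$ and $\ell(v)+\frac12$ to each receiver $v$. Charge a further $H$ to each sending source. The charges to a node are at least its contribution to the change in $\Psi$, also when it both sends and receives. So if $c_t$ pebbles are created in round $t$, then $\Psi$ increases by at most $Hc_t-\gamma_t$. Since $\Psi$ starts at $0$ and is never negative, (a) follows.

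(b) The path has at most $H/2-1$ inner nodes. It skips every integer in $\{1,\dots,H-1\}$ that is not the level of an inner node. ∎

### Reduction to batches

In the *batch problem*, some nodes are *owners*. Each owner holds a set of tokens, its *batch*. Every node must learn the union of the batches. With $s$ owners, the owners and batch sizes can be announced in $O(sn)$ rounds.

**Lemma 5.** Let $1\le\sigma\le n$. Against either adversary, $k$-gossip reduces to $O(kn/\sigma)$ rounds of flooding and $O(\log n)$ batch problems. W.h.p. each of these has $O(\sigma\log n)$ batches, of total size $O(k\log n)$.

*Proof.* Flood each token for $\lceil n/\sigma\rceil$ rounds. Let $S_v$ be the resulting token set of $v$. Let $c(x)\ge n/\sigma$ be the number of sets $S_v$ containing $x$.

For $j=0,\dots,\lceil\log_2\sigma\rceil$, sample each node with probability $\min(1,\lambda2^j/n)$. The batch of a sampled node $v$ consists of the tokens of $S_v$ not delivered in earlier iterations. Solve this batch problem.

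W.h.p. every token with $c(x)\ge n/2^j$ has a sampled holder, and so is delivered by the end of iteration $j$. Thus all tokens are eventually delivered. A token still undelivered at the start of iteration $j$ has $c(x)\le 2n/2^j$, so w.h.p. it lies in $O(\lambda)$ batches. The number of sampled nodes is $O(\sigma\lambda)$ w.h.p. ∎

## 3. The oblivious adversary: proof of Theorem 1

Apply Lemma 5 with $\sigma=\lceil\sqrt k\rceil$. It remains to solve, in $\tilde O(n\sqrt k)$ rounds, a batch problem with $O(\sqrt k\log n)$ batches of total size $O(k\log n)$. Put
$$L=\lambda\lceil\sqrt k\rceil,\qquad \rho=\lambda L,\qquad H=4\rho+2 .$$

Each node becomes a *hub* independently with probability $1/L$. Give hubs weight $\omega(v)=L$ and other nodes weight $1$. The graphs are fixed in advance, so w.h.p. the following hold throughout the first $n^2$ rounds.

1. The total weight is at most $3n$, and the hubs have total weight at least $n/2$.
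2. In each $G_t$, every node is within distance $\rho$ of a hub.
3. Every backward ball for $\rho$ consecutive rounds contains a hub.

Properties 2 and 3 hold because they concern polynomially many fixed sets, each of size at least $\min(n,\rho)$.

### Spreading one batch

Fix a batch $B$ and put $K=\lambda|B|\le L^2$. A node is *complete* if it is the owner or has collected $K$ pebbles with distinct serial numbers. Only complete nodes supply fresh pebbles from $B$.

No decision in the two procedures below depends on which tokens the pebbles carry. We may therefore fix all movements first and draw the tokens afterwards. A given set of $K$ pebbles misses a given token with probability at most $e^{-\lambda}$. By a union bound and induction on time, w.h.p. every complete node holds all of $B$ and can supply the pebbles required of it.

**Push.** Run the relay rule. The owner and the complete hubs are sources. The other hubs are sinks, and collect what they absorb. All remaining nodes are relays.

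**Lemma 6.** After $T$ rounds of Push, either all hubs are complete or at least $T/2$ pebbles have been created. Each pebble lies at exactly one node, and node $v$ holds at most $H\omega(v)$ pebbles.

*Proof.* Suppose a sink remains. By property 2, every node is within distance $\rho$ of a source or a sink. Both kinds exist and the graph is connected, so some source is within distance $2\rho+1=H/2$ of a sink. Now apply Lemma 4.

The relay rule never duplicates a pebble. A relay holds at most $H$ pebbles, and a hub holds at most $K\le HL$. ∎

**Mix.** After Push, each relay takes its stack as its collection. Then run $n+\lceil2nK/L\rceil+1$ rounds as follows. Every complete node broadcasts a fresh pebble. Every incomplete node broadcasts a uniformly random pebble from its collection, if it has one, and keeps a copy. Incomplete nodes collect every pebble they hear.

**Lemma 7.** W.h.p., at the start of some round of Mix, the incomplete nodes together hold fewer than $LK$ distinct pebbles.

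*Proof.* Call it a *gain* when an incomplete node receives a pebble that is new to it. Consider a round at whose start the incomplete nodes hold at least $LK$ distinct pebbles.

For each such pebble $x$, the set of its incomplete holders is nonempty and omits the owner. Let $x$ record an edge $u_xv_x$ leaving this set, with $u_x$ inside it. For each incomplete node $u$, define an indicator $I_u$.

- If $u$ has a complete neighbour, put $I_u=1$. Here $u$ gains a fresh pebble.
- Otherwise, put $I_u=1$ exactly when $u$ broadcasts a pebble $x$ with $u_x=u$. Then $v_x$ is incomplete and gains $x$.

Different nodes $u$ account for different gains, and the $I_u$ are independent. An incomplete node holds fewer than $K$ pebbles, so $\mathbb E I_u\ge|\{x:u_x=u\}|/K$. Thus $\sum_u\mathbb E I_u\ge L\ge\lambda$, and w.h.p. the round has at least $L/2$ gains.

There are at most $n$ rounds in which some node becomes complete. All other rounds together contain fewer than $nK$ gains. So w.h.p. at most $n+2nK/L$ rounds are of the kind considered. ∎

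Let $N\le n/2$ be a positive integer. Run Push for $2(NH+LK)$ rounds, and then run Mix. We claim that w.h.p.
$$\text{the complete nodes have total weight at least }N. \tag{1}$$
If all hubs are complete, this is property 1. Otherwise Push created at least $NH+LK$ pebbles. By Lemma 7, for at least $NH$ of them, the node holding the pebble at the end of Push is now complete. Lemma 6 gives (1).

### Halving the number of batches

Suppose there are $s\ge50\lambda$ batches. Put $N=\lceil12\lambda n/s\rceil\le n/2$, and establish (1) for each batch in turn.

Each node $v$ then volunteers independently with probability $\min(1,s\omega(v)/(12n))$. The expected number of volunteers is at most $s/4$, so w.h.p. there are at most $s/2$. By (1), the probability that no volunteer is complete for a given batch is at most $e^{-\lambda}$.

Assign each batch to the volunteer with the smallest identifier that is complete for it. This takes $n$ rounds per batch. Each chosen volunteer becomes the owner of the union of its assigned batches. There are now at most $s/2$ batches. Their union is unchanged, and their total size has not grown.

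The values $K$ of all batches sum to $O(k\log^2 n)=O(L^2)$. So one halving step takes
$$O(sNH+L^3+sn+nL)=\tilde O(n\sqrt k)$$
rounds, using $k\le n$. After $O(\log n)$ steps, fewer than $50\lambda$ batches remain.

### Finishing

For each remaining batch, run Push for $7nH$ rounds. The network can hold at most $3nH$ pebbles, so by Lemma 6 every hub becomes complete. Then flood the tokens of the batch from the hubs, in increasing order, for $\rho$ rounds each. By property 3, every node receives every token. This takes $O(\lambda(nH+k\rho))=\tilde O(n\sqrt k)$ rounds in total. ∎

## 4. The weakly adaptive adversary: proof of Theorem 2

This adversary sees the hubs and the contents of the pebbles, so we need a different argument. The Sym-Diff protocol makes fast progress unless the nodes fall into a few nearly identical classes. We use the relay rule to split these classes. They can then merge again only if many tokens are learned.

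Let $d$ be the least power of two with $d^{13}\ge n$, and put
$$w=d^{12},\qquad m=d^5,\qquad H=2m,\qquad y=d^7,\qquad W=96d^2w .$$

**Proposition 8.** A set of $w$ tokens held by one node, the *root*, can be delivered to all nodes in $\tilde O(d^{24})$ rounds w.h.p.

To deduce Theorem 2, apply Lemma 5 with $\sigma=d$. Cut the batches of each batch problem into $O(d\log n)$ pieces of size $w$, padding with dummy tokens. Deliver the pieces one at a time. The total is $\tilde O(n^2/d+d^{25})=\tilde O(n^{25/13})$ rounds.

We now prove the proposition. The root numbers its tokens $1,\dots,w$. The *state* is the family of token sets $T_v$, which only grow. The *deficit* of $v$ is $w-|T_v|$.

### Sym-Diff and tame states

In a *Sym-Diff round*, each edge $e=uv$ with $D_e=T_u\triangle T_v\ne\emptyset$ independently samples a uniform token of $D_e$. The end holding that token sends it to the other end.

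Dutta et al. [6] give a private-coin protocol that samples from the symmetric difference of two subsets of $[w]$, within statistical distance $\varepsilon$ of uniform, using $O(\log^{3/2}(w/\varepsilon))$ bits. We take $\varepsilon$ to be a small inverse polynomial in $n$ and test equality by fingerprints. We may then treat the sampling as exact.

Call a state *tame* if there is a set $Y$ of at most $d^2$ tokens such that the sets $T_v\setminus Y$ take at most $d$ values.

**Lemma 9.** W.h.p. only $O(d^{24})$ Sym-Diff rounds start in a state that is not tame.

*Proof.* We show that such a round samples at least $d/4$ distinct tokens with probability at least $1/3$. This suffices, because each sampled token reduces the total deficit, which starts at most $nw\le d^{25}$.

Call $e$ *long* if $|D_e|>d$. Suppose there are at least $d$ long edges, and fix $d$ of them. The number of distinct tokens they sample is at most $d$, and its mean is at least $\sum_{j=0}^{d-1}(1-j/d)\ge d/2$. So it is at least $d/4$ with probability at least $1/3$.

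Otherwise, deleting the long edges leaves at most $d$ components. Let $Y$ be the union of the sets $D_e$ over the remaining edges. Then $T_v\setminus Y$ is constant on each component, so $|Y|>d^2$. Assign each $x\in Y$ to one remaining edge $e$ with $x\in D_e$. The number of edges that sample a token assigned to them is a sum of independent indicators, with mean at least $|Y|/d>d$. A Chernoff bound finishes the proof. ∎

### The algorithm

There is one *stage* for each $\mu=w/2,w/4,\dots,w/d$. Its aim is that at most $m$ nodes have deficit greater than $\mu$. Put
$$h=\mu/m,\qquad \Delta=\mu/(4d)\ge d^{10}/4 .$$
A stage consists of $\lceil C'd^{10}\log n\rceil$ *epochs*, for a large constant $C'$. Each epoch has three steps.

**Step 1.** Run $W$ Sym-Diff rounds. Nodes remember their history.

**Step 2.** The root now chooses and floods three random objects, each described by $O(\log n)$ bits:

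- a uniformly random round $t$ of Step 1;
- a set $R\subseteq[w]$ that contains tokens pairwise independently with probability $1/(16d^2)$;
- a fingerprint function for subsets of $[w]$, given by polynomial evaluation at a random point.

For the rest of the epoch, $T_v$ and deficits refer to the start of round $t$. Nodes with equal fingerprints of $T_v\cap R$ form a *group*. List up to $d+1$ groups $A$, each with the least deficit $\delta_A$ of its members.

If there are more than $d$ groups, or if every $\delta_A\le\mu/2$, stay idle in Step 3. Otherwise, since the root's group has value $0$, there are consecutive values $a<b$ among the $\delta_A$ with
$$a\le\mu/2,\qquad b-a\ge\mu/(2d).$$
Take the first such pair. Nodes in groups with $\delta_A\le a$ are *suppliers*. The other groups, and their nodes, are *needy*.

**Step 3.** For $W$ rounds, run one copy of the relay rule for each needy group $A$. In each round, every edge chooses a uniform colour in $[d]$ and is used only by the copy with that number. The roles in the copy for $A$ are as follows.

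- Every supplier $u$ is a source and supplies fresh pebbles from $T_u$.
- Every node of $A$ is a sink until it is *exhausted*.
- Every exhausted node, from any group, is a relay.

Other nodes do not take part in this copy. A sink $v$ keeps the tokens it absorbs. It *counts* an absorbed pebble if its token is outside $T_v$, including repeated tokens. It becomes exhausted when it has counted $h$ pebbles.

An epoch takes $O(W+dn)=O(d^{14})$ rounds.

### Analysis of an epoch

Call an epoch *calm* if at least half the rounds of Step 1 start in tame states. Call it *good* if all of the following hold:

- the state at time $t$ is tame;
- there are at most $d$ groups;
- for some set $Y'$ of at most $y$ tokens, the sets $T_v$ within each group agree outside $Y'$.

**Lemma 10.** Given any history up to the end of Step 1 of a calm epoch, the epoch is good with probability at least $1/3$.

*Proof.* With probability at least $1/2$ the chosen state is tame. Let $Y$ witness this, and let $S_1,\dots,S_g$, with $g\le d$, be the values of $T_v\setminus Y$.

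The set $R$ meets $Y$ with probability at most $1/16$. By Chebyshev's inequality, it misses a fixed set of size at least $128d^4$ with probability at most $1/(8d^2)$. So with probability at least $7/8$, it avoids $Y$ and meets every $S_i\triangle S_j$ of size at least $128d^4$. W.h.p. the fingerprints have no collisions.

In this case there are at most $d$ groups. Let $Y'$ be the union of $Y$ and all the sets $S_i\triangle S_j$ of size less than $128d^4$. Sets within a group agree outside $Y'$, and $|Y'|\le d^2+64d^6\le y$. ∎

**Lemma 11.** Suppose an epoch is good and more than $m$ nodes have deficit greater than $\mu$ at time $t$. Then w.h.p., in every tame state after the epoch, the total deficit is smaller than at time $t$ by $\Omega(d^3\mu/\log n)$.

*Proof.* Deficits within a group differ by at most $y\le\mu/2$. Hence Step 3 is executed, and every node of deficit greater than $\mu$ is needy.

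Call a pebble of the copy for $A$ *useful* if its token lies outside $Y'\cup\bigcup_{v\in A}T_v$. This set has size at most $w-b+y$, while every supplier has at least $w-a-y$ tokens. So every supplier has at least $b-a-2y\ge\Delta$ tokens that are useful for $A$. A useful pebble is counted whenever it is absorbed.

*Claim 1. W.h.p. at least $\mu$ pebbles are counted in Step 3.*

While fewer than $\mu=mh$ pebbles have been counted, fewer than $m$ nodes are exhausted. So some needy node is not exhausted. Take a shortest path in the current graph from the suppliers to the unexhausted needy nodes. Its inner nodes are all exhausted. It is therefore a source-to-sink path with at most $m=H/2$ edges, in the copy for the group of its last node.

By Lemma 4(b), this path skips at least $H/2$ integers. The colours are chosen after the graph, so each of these integers is skipped by an edge of the right colour with probability at least $1/d$. Thus the quantity $\gamma/H\in[0,1]$ for this copy and round has conditional mean at least $1/(2d)$.

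Suppose the count stays below $\mu$ for all $W$ rounds. Outside an event of negligible probability, the following then hold. By a Chernoff bound and Lemma 4(a), at least $W/(4d)=24dw$ pebbles are created. Each is useful with conditional probability at least $\Delta/w$, so at least $12d\Delta=3\mu$ are useful. The stacks hold at most $dmH=2d^{11}\le2\mu$ pebbles. So at least $\mu$ useful pebbles were absorbed, a contradiction. This proves Claim 1.

Consider the end of the first round in which the count reaches $\mu$. Let $P_A$ be the number of pebbles counted by group $A$ by then, and put $P=\sum_AP_A\ge\mu$. Let $U_A$ be the number of useful pebbles created for $A$ by then. Fewer than $m$ nodes have acted as relays, so $U_A\le P_A+mH$. Hence $\sum_AU_A\le3P$.

*Claim 2. W.h.p., for every $A$, each token is carried by at most $M_A=O(U_A/\Delta+\log n)$ of the pebbles created for $A$ by then.*

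Fix $A$ and a token $x$. List, in order of creation, the pebbles for $A$ that are useful or carry $x$. Each listed pebble carries $x$ with conditional probability at most $1/\Delta$. So w.h.p., for every $r$, at most $2r/\Delta+O(\log n)$ of the first $r$ carry $x$. If $M$ of those created so far carry $x$, this gives $M\le2(U_A+M)/\Delta+O(\log n)$. This proves Claim 2.

Since $d\le P/\Delta$, we obtain
$$\sum_AM_A=O(P\log n/\Delta). \tag{2}$$

Now take any later tame state. Let $Y''$ be its exceptional token set, and partition the nodes into at most $d$ classes $F$ whose token sets agree outside $Y''$. Discard the counted pebbles with tokens in $Y'\cup Y''$. By (2), at most $2y\sum_AM_A=o(P)$ are discarded, so at least $P/2$ remain.

Let $Q_{A,F}$ be the number of remaining pebbles counted by nodes of $A\cap F$. Then $A\cap F$ has at least $Q_{A,F}/h$ nodes, and these pebbles carry at least $Q_{A,F}/M_A$ distinct tokens.

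Each such token lies outside $Y'$ and was missing from one node of $A$ at time $t$, so it was missing from all of $A$. It lies outside $Y''$ and is now held by one node of $F$, so it is now held by all of $F$. By Cauchy–Schwarz and (2), the total deficit has therefore fallen by at least
$$\sum_{A,F}\frac{Q_{A,F}^2}{hM_A}\ \ge\ \frac{(P/2)^2}{hd\sum_AM_A}\ =\ \Omega\!\left(\frac{P\Delta}{hd\log n}\right).$$
Finally, $P/h\ge m$ and $m\Delta/d=d^3\mu/4$. ∎

### Proof of Proposition 8

Inductively, at the start of stage $\mu$ at most $m$ nodes have deficit greater than $2\mu$. The total deficit is then at most $2\mu n+mw\le3d^{13}\mu$.

By Lemma 9, only $O(d^{24}/W)=O(d^{10})$ epochs are not calm. By Lemma 10, w.h.p. the stage has $\Omega(C'd^{10}\log n)$ good epochs.

Suppose the stage misses its aim. Then Lemma 11 applies to all its good epochs. The chosen state of each good epoch is tame. So the total deficit falls by $\Omega(d^3\mu/\log n)$ between the chosen times of any two consecutive good epochs. For large $C'$ these decreases add up to more than $3d^{13}\mu$, a contradiction.

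After the last stage, the total deficit is at most $nw/d+mw\le2d^{24}$. While it is positive, every Sym-Diff round reduces it, because the root holds all tokens and the graph is connected. So $2d^{24}$ further Sym-Diff rounds finish the task. The total number of rounds is $O(d^{24}\log^2n)$. ∎

## 5. Broadcast schedules: proof of Theorem 3

### Shifting

A *slot system* gives each node one slot, initially empty, which can hold one pebble. Suppose the first node of a path has an extra pebble. A *shift* along the path takes one round and works as follows.

The first node sends the extra pebble to the second. Each later node stores the arriving pebble and simultaneously sends the previous content of its slot onward. The shift stops at the first empty slot, and we then call it a *stall*. If there is no empty slot, the previous content of the last node's slot is *released*. On a one-node path, the extra pebble itself is released.

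Every stall fills a slot, and slots never become empty again. So **a slot system has at most $n$ stalls**. A released pebble was already at the last node when the round began, so that node can broadcast it in the same round.

**Lemma 12.** Any chosen node $z$ can collect all tokens in $O(n\log n)$ rounds.

*Proof.* Suppose $z$ lacks $r$ tokens. For each of them, let one holder prepare $\lceil2n/r\rceil$ pebbles carrying it. Using a new slot system, shift one prepared pebble towards $z$ in each round. This takes at most $2n+r\le3n$ rounds. At most $n$ pebbles remain in slots, so $z$ now lacks at most $r/2$ tokens. Repeat. ∎

**Lemma 13.** Let $X$ be a set of at least $\lambda$ nodes of a tree. The nodes can be partitioned into subtrees, called *parts*, with two properties. Each part has at least $\lambda$ nodes of $X$. Each part has a *centre* whose removal leaves components, called *branches*, with fewer than $\lambda$ nodes of $X$ each.

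*Proof.* Root the tree. Repeatedly choose a deepest node whose remaining subtree has at least $\lambda$ nodes of $X$. Remove that subtree as a part, with the chosen node as its centre. The final remainder has fewer than $\lambda$ nodes of $X$. If it is nonempty, attach it to the last centre as one more branch. ∎

### The schedule

Let $X_0$ be the set of all nodes. Obtain $X_{j+1}$ by keeping each node of $X_j$ independently with probability $1/2$. Stop at the first $J$ with $|X_J|<\lambda$. W.h.p. $J=O(\log n)$.

By Lemma 12, all nodes of $X_J$ can be given all tokens in $O(n\log^2n)$ rounds. It remains to show the following: if the nodes of $X_{j+1}$ hold all tokens, then the nodes of $X_j$ can be given all tokens in $O(\lambda(n+\lambda k))$ rounds.

Call the nodes of $X_{j+1}$ *sources* and those of $X_j\setminus X_{j+1}$ *targets*. Use one common slot system and a private slot system for each target.

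In round $t$, apply Lemma 13 to $X_j$ and a spanning tree of $G_t$, by a fixed rule. The adversary is oblivious, so given $X_j$ the parts are independent of $X_{j+1}$. Hence w.h.p. every part in every round contains a source.

In each part, let $c$ be the centre and choose a source $v$. Do one of the following, each with probability $1/2$. All paths are taken inside the part.

- **(A)** Choose a uniformly random target from each branch that has a target and does not contain $v$. Also choose $c$ if it is a target. Shift a fresh pebble from $v$ to $c$ in the common system. If a pebble is released, then for each chosen target $u$, shift a copy of it from $c$ to $u$ in the private system of $u$.
- **(B)** If $v\ne c$ and the branch of $v$ has a target, choose a uniformly random such target $u$. Shift a fresh pebble from $v$ to $u$ in the common system.

A pebble is *delivered* to $u$ if it is released from the private system of $u$, or released at $u$ in (B).

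Every node broadcasts at most one pebble per round. Indeed, the parts are disjoint, the paths in (A) meet only at $c$, and $c$ sends the same pebble into all branches.

In every round, a given target $u$ is chosen with probability at least $1/(2\lambda)$. So within $O(\lambda(n+\lambda k))$ rounds, w.h.p. it is chosen at least $2n+\lambda k$ times. At most $n$ of these occasions are lost to stalls of the common system, and at most $n$ to stalls of its private system. On every other occasion a pebble is delivered to $u$.

These pebbles are distinct, because a pebble leaves the common system only once, and at most one copy of it is then directed to $u$. The movements are independent of the tokens carried. So $u$ receives at least $\lambda k$ independent uniform tokens, and w.h.p. these include all $k$ tokens.

Summing over the $O(\log n)$ values of $j$ gives $O(n\log^2n+k\log^3n)$ rounds. The scheduler has used only the current graph and the past. ∎

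## 6. What remains open

Theorems 1 and 2 show that subquadratic distributed gossip is possible, but they do not determine the best exponent. In particular, $\tilde O(n)$ rounds is not ruled out. Both algorithms also use a short exchange of control bits before tokens are sent. I do not know whether a subquadratic bound holds against an oblivious adversary when each graph permits only one broadcast per node, made with no information about the neighbours.
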